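\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}
\title{The Second Main Theorem on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Second Main Theorems of Carlson--Griffiths and of Cartan--Nochka on the geodesic balls of an arbitrary complete K\"ahler manifold, with a logarithmic remainder and no bound on the curvature. In particular, the Gauss map of every complete non-flat minimal surface in $\R^3$ satisfies Nevanlinna's defect relation with the constant $4$.
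\end{abstract}
\maketitle

\section{Introduction}

Nevanlinna's Second Main Theorem \cite{Nev} dates from the 1920s, and Cartan \cite{Cartan} carried it over to curves in projective space in 1933. In the 1970s, Carlson--Griffiths \cite{CG}, Griffiths--King \cite{GK} and Stoll \cite{Stoll} allowed the source to be a manifold with a parabolic exhaustion. A complete K\"ahler manifold seldom has such an exhaustion, but it always has its geodesic balls. In 2008, following the probabilistic approach of Carne \cite{Carne}, Atsuji \cite{At1} proved a Second Main Theorem on these balls. His remainder contains pointwise bounds for the Ricci curvature and for the gradient of the Green function, and it need not be small compared with the characteristic. Good remainders have since been obtained under hypotheses on the curvature (see \cite{At2}, \cite{Dong1}, \cite{Dong2}). Prescribed balls and parabolic exhaustions are also studied in the recent preprint \cite{PB}. To our knowledge, the problem of proving the theorem with a logarithmic remainder on an \emph{arbitrary} complete K\"ahler manifold has remained open, even in dimension one. This is the problem we treat.

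The standard test case is the Gauss map of a complete minimal surface in $\R^3$. Here the curvature may be unbounded and the topology infinite. Fujimoto \cite{F88} proved that this map omits at most four values unless the surface is flat; see \cite{MO}, \cite{F90}, \cite{Ru91} for refinements and for surfaces in higher codimension. The quantitative forms of these results, from \cite{F85} and \cite{F90} to recent work such as \cite{QC}, concern \emph{modified} or \emph{non-integrated} defects. These are defined by the existence of auxiliary potentials, rather than by counting preimages. For sources of higher dimension, the method of \cite{F85} also requires the universal cover to be a ball or $\C^m$.

Our starting point is the work of Ru and Sibony \cite{RS}. They prove the Second Main Theorem for a map $f$ on a disc of radius $R$ under the condition
\begin{equation}\label{index}
\int_0^R \exp(cT_f(s))\,ds=\infty .
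\end{equation}
Their idea is to run the Calculus Lemma with the weight $\exp(cT_f)$, which costs a term $cT_f$ in the final inequality. Now (\ref{index}) says that the radial metric $\exp(cT_f(|z|))\,|dz|$ is complete, and the cost $cT_f$ is exactly the integrated curvature of this metric. We show that any complete K\"ahler metric, radial or not, can serve as their weight, at the same price.

We fix the notation. Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Throughout, $(M,\alpha)$ is a connected, non-compact, complete K\"ahler manifold of dimension $m$, with volume form $dV=\alpha^m/m!$ and Laplace--Beltrami operator $\Delta$. Fix $o\in M$. Let $\rho$ be the distance to $o$, let $B_r=\{\rho<r\}$, and let $g_r$ be the Dirichlet Green function of $B_r$, with $\Delta g_r=-2\pi\delta_o$. For a $(1,1)$-current $S$ of order zero, set
$$T(r,S)=\int_{B_r}g_r\,S\wedge\frac{\alpha^{m-1}}{(m-1)!}.$$
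Let $X$ be a projective manifold, and let $\omega>0$ be the curvature form of an ample line bundle on $X$. On $\PP^n(\C)$ we take the Fubini--Study form. For a holomorphic map $f:M\to X$, a Hermitian line bundle $L$, and a divisor $D$ not containing $f(o)$, put
$$T_f(r)=T(r,f^*\omega),\quad T_{f,L}(r)=T(r,f^*c_1(L)),\quad N_f(r,D)=T(r,[f^*D]).$$
We write $N^{(k)}_f$ when multiplicities are truncated at level $k$. For $M=\C$ these are the classical functions. The defect of a hyperplane $H$ is
$$\delta_f(H)=1-\limsup_{r\to\infty}\frac{N_f(r,H)}{T_f(r)},$$
and $\delta_f^{(k)}(H)$ is defined in the same way from $N^{(k)}_f$.

Let $\Ric_1\le\dots\le\Ric_m$ be the eigenvalues of the Ricci tensor on the holomorphic tangent bundle. For $1\le p\le m$, set
$$\kappa_p=\max\{0,-(\Ric_1+\dots+\Ric_p)\},\qquad \K_p(r)=\frac1{2\pi}\int_{B_r}g_r\kappa_p\,dV.$$
Thus $2\kappa_m$ is the negative part of the scalar curvature, and $\K_m\le\frac mp\K_p$. When $m=1$, $\kappa_1$ is the negative part of the Gauss curvature.

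\begin{definition}\label{gauge}
A {\bf gauge} on $M$ is a function of one of the following two kinds:

(a) $v(r)=\log(e+\Vol B_r)$;

(b) $v(r)=1+T(r,\Theta)$, where $\Theta$ is the curvature form of a Hermitian holomorphic line bundle on $M$, with $\Theta\ge0$ everywhere and $\Theta>0$ at some point.
\end{definition}

Only the logarithm of the gauge will appear. If $f$ has rank $m$ at some point, then $1+T_f$ is a gauge, so the gauge disappears from the statements. This is always the case for non-constant maps when $m=1$. The symbol $\|$ means that an inequality holds for all $r\ge2$ outside a set $E$ with $\int_E dr/r<\infty$.

Here are the results.

\begin{theorem}[The Second Main Theorem]\label{main}
Let $M$ be a complete K\"ahler manifold as above, with a gauge $v$. Let $X$ be a projective manifold of dimension $n\ge1$, and let $D$ be a reduced divisor on $X$ with simple normal crossings, possibly empty. If $f:M\to X$ is holomorphic and has rank $n$ at some point, then
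\begin{align*}
T_{f,K_X+D}(r)+n\log r\ \le\ & N^{(1)}_f(r,D)+\K_n(r)\\
&+O\big(\log(2+T_f(r)+\K_n(r)+v(r))\big)\quad\|.
\end{align*}
If $n=m$, the term $v(r)$ can be omitted.
\end{theorem}

\noindent{\bf Remarks}. (a) For $n=m$, the only geometric quantity in the inequality is the Green integral of the negative part of the scalar curvature. Nothing is assumed about the Ricci curvature, the volume, or the topology.

(b) For $n<m$, the gauge contributes at worst $O(\log\log\Vol B_r)$. We do not know whether this contribution can always be removed.

(c) The term $n\log r$ has the favourable sign, so $f$ is not required to grow fast.

\medskip
For the Gauss map of a minimal surface in $\R^3$ one has $\K_1=2T_f$. This leads to the following statement.

\begin{theorem}\label{gauss}
Let $M$ be a complete, oriented, non-flat minimal surface immersed in $\R^3$, with Gauss map $f:M\to\PP^1(\C)$. For distinct points $a_1,\dots,a_q$,
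$$(q-4)T_f(r)+\log r\le\sum_{j=1}^qN_f^{(1)}(r,a_j)+O\big(\log(2+T_f(r))\big)\quad\|.$$
Moreover $T_f(r)\to\infty$, and
$$\sum_{j=1}^q\delta^{(1)}_f(a_j)\le 4-\limsup_{r\to\infty}\frac{\log r}{T_f(r)}.$$
\end{theorem}

The constant $4$ and the coefficient of $\log r$ are both sharp (see Section 2). The theorem contains Fujimoto's bound of four omitted values. It also contains Osserman's bound of three for surfaces of finite total curvature \cite{Oss}. It does not decide whether Osserman's bound is attained.

Next we consider hyperplanes. The rank of $f$ is now arbitrary.

\begin{theorem}\label{cartan}
Let $M$ be a complete K\"ahler manifold as above, with a gauge $v$. Let $f:M\to\PP^n(\C)$ be a holomorphic map whose image spans a linear subspace of dimension $k\ge1$. Let $H_1,\dots,H_q$ be hyperplanes in general position, none of which contains $f(o)$. Then
\begin{align*}
(q-2n+k-1)T_f(r)+k\log r\ \le\ &\sum_{j=1}^qN_f(r,H_j)+\frac{k(2n-k+1)}2\K_1(r)\\
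&+O\big(\log(2+T_f(r)+\K_1(r)+v(r))\big)\quad\|.
\end{align*}
If $k=n$, then $N_f$ can be replaced by $N_f^{(n)}$. If $f$ has rank $m$ at some point, the term $v(r)$ can be omitted.
\end{theorem}

Let $c_1(K_M)$ denote the curvature form of the canonical bundle for the metric induced by $\alpha$.

\begin{corollary}\label{defect}
In Theorem \ref{cartan}, assume that $c_1(K_M)\le c\,f^*\omega$ for a constant $c\ge0$, and that $\log v(r)=o(T_f(r)+\log r)$. Then $T_f(r)\to\infty$ and
$$\sum_{j=1}^q\delta_f(H_j)\le(2n-k+1)\Big(1+\frac{ck}2\Big).$$
\end{corollary}

The condition on $v$ holds if $f$ has rank $m$ somewhere, or if $M$ has polynomial volume growth. By Lemma \ref{fmt} below, it also holds if $M$ carries a smooth, bounded, strictly plurisubharmonic function, as the ball does.

\begin{corollary}\label{gauss2}
Let $f:M\to\PP^n(\C)$ be one of the following maps, assumed non-constant:

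(a) the generalized Gauss map of a complete oriented minimal surface immersed in $\R^{n+1}$;

(b) the Gauss map, in Pl\"ucker coordinates, of a complete complex manifold of any dimension immersed in $\C^N$.

Then, for hyperplanes $H_1,\dots,H_q$ in general position not containing $f(o)$,
$$\sum_{j=1}^q\delta_f(H_j)\le\frac{(n+1)(n+2)}2 .$$
\end{corollary}

In (a) the bound is attained by omitted hyperplanes (see \cite{F90} and \cite{Kat}). In (b) there is no assumption on the universal cover. By Lemma \ref{fmt}, the defects used here are at least as large as the corresponding non-integrated defects of \cite{F85}.

The new ingredient is the Calculus Lemma of Section 3. Instead of the harmonic measure of a geodesic sphere, we use the law of a Brownian motion killed just before it reaches the sphere. This law has an explicit density. The depth at which the killing occurs is controlled by an entropy, in the spirit of the inequalities between drift and entropy for Brownian motion (see \cite{Led}). The entropy is then bounded by means of one square-integrable holomorphic section. The proofs are written analytically and use no probability theory. Once the lemma is available, Sections 4 and 5 follow the classical strategy.

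\section{Examples and an application}

\noindent{\bf Example 1}. Let $f$ be a non-constant meromorphic function on the disc of radius $R$, satisfying (\ref{index}) for some $c>0$. Give the disc the complete metric $\exp(cT_f(|z|))|dz|$. The geodesic balls centred at $0$ are the round discs, so our functions are the classical ones up to a change of parameter. The current $dd^c(2T_f(|z|))$ is the average of $f^*\omega$ under rotations. Hence $\K_1=cT_f$. Theorem \ref{main} gives $\sum\delta_f(a_j)\le2+c$, which is the defect relation of \cite{RS}.

\medskip
\noindent{\bf Example 2}. Let $M\subset\R^3$ be a complete non-flat minimal surface of finite total curvature. It has genus $\gamma$ and $s$ ends, of multiplicities $I_1,\dots,I_s$. Put $I=\sum I_j$. The $j$-th end is a punctured disc with a coordinate $t$ for which $\rho\asymp|t|^{-I_j}$. Let $u$ be harmonic on $M\setminus\{o\}$, with the same pole as $g_r$ at $o$, and with $u=(I_j/I)\log|t|+O(1)$ at the $j$-th end. The maximum principle gives $g_r=u+I^{-1}\log r+O(1)$ on $B_r$. Therefore the Gauss map satisfies
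$$T_f(r)=\frac{\deg f}I\log r+O(1),\qquad N^{(1)}_f(r,a)=\frac{\#f^{-1}(a)}I\log r+O(1),$$
and Theorem \ref{gauss} becomes
$$(q-4)\deg f+I\le\sum_j\#f^{-1}(a_j)$$
(compare \cite{KKM}). Suppose that the $a_j$ include all critical values and all values at the ends. Then equality holds, by the Riemann--Hurwitz formula and the relation $2\deg f=2\gamma-2+s+I$ of \cite{JM}. So the coefficient of $\log r$ cannot be increased.

\medskip
\noindent{\bf Example 3}. The Gauss map of Scherk's doubly periodic surface omits four values, so the constant $4$ cannot be lowered. Theorem \ref{gauss} shows that $T_f(r)/\log r\to\infty$ for every complete non-flat minimal surface whose Gauss map omits four values.

\medskip
\noindent{\bf Example 4}. If $M$ has non-negative Ricci curvature, then $\K_p=0$ and $\log(e+\Vol B_r)=O(\log r)$. The contribution of the gauge is absorbed by $n\log r$, and we obtain
$$T_{f,K_X+D}(r)\le N_f^{(1)}(r,D)+O\big(\log(2+T_f(r))\big)\quad\|,$$
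exactly as on $\C^m$.

\medskip
The next statement should be compared with the Schwarz lemmas for volume forms in \cite{Yau} and \cite{MY}. Its proof uses neither a lower bound for the Ricci curvature nor the Omori--Yau maximum principle.

\begin{theorem}
Let $M$ be as above, with non-negative scalar curvature. Let $(X,D)$ be as in Theorem \ref{main}, with $\dim X=m$ and $K_X+D$ big. Then the Jacobian of every holomorphic map $f:M\to X\setminus D$ vanishes identically.
\end{theorem}

\begin{proof}
Suppose not. A multiple of $K_X+D$ is the sum of an ample divisor and an effective divisor, and the latter does not contain $f(M)$. Lemma \ref{fmt} then gives $T_{f,K_X+D}\ge cT_f-O(1)$ for some $c>0$. Since $\K_m=0$, Theorem \ref{main} yields
$$cT_f(r)+m\log r\le O\big(\log(2+T_f(r))\big)\quad\|.$$
This is impossible for large $r$.
\end{proof}

\section{The Calculus Lemma}

\noindent{\bf A. The Green--Jensen formula}. We first smooth out the pole. Choose $t_0$ so large that $\{g_1\ge t_0\}$ is compact in $B_1$. Let $\chi$ be a smooth convex function which vanishes for $t\le t_0$ and has slope $1$ for $t\ge t_0+1$. Then
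$$\Delta\chi(g_1)=2\pi(\nu-\delta_o),$$
where $\nu$ is a smooth probability measure with compact support in $B_1$.

\emph{From now on, for $r\ge1$, the symbol $g_r$ denotes $g_r-\chi(g_1)$.} This changes each function in Section 1 by a constant. The new $g_r$ is the solution in $H^1_0(B_r)$ of $\Delta g_r=-2\pi\nu$, extended by zero. It is bounded and non-negative, and it increases with $r$. With this convention the condition $f(o)\notin D$ can be relaxed to $f(M)\not\subset D$.

Call a function $u$ \emph{admissible} if it is locally a difference of plurisubharmonic functions.

\begin{lemma}[First Main Theorem]\label{fmt}
If $u$ is admissible, then
$$T(r,dd^cu)\le\frac12\Big(\sup_{B_r}u-\int u\,d\nu\Big).$$
In particular $N_f(r,D)\le T_{f,D}(r)+O(1)$ when $D$ is effective.
\end{lemma}

\begin{proof}
We have $dd^cu\wedge\alpha^{m-1}/(m-1)!=\frac1{4\pi}\Delta u\,dV$. If $B_r$ is replaced by a smooth subdomain containing the support of $\nu$, Green's formula shows that the left side equals $\frac12(\int u\,d\pi-\int u\,d\nu)$, where $\pi$ is a probability measure on the boundary. Let the subdomain increase to $B_r$. For the last assertion take $u=\log|s_D\circ f|^2$, where $s_D$ is the canonical section.
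\end{proof}

The function $g_r$ attains its maximum on the support of $\nu$. For $r\ge2$, the difference $g_r-g_2$ is non-negative and harmonic on $B_2$. So Harnack's inequality gives, for each non-constant $f$,
\begin{equation}\label{harnack}
\sup g_r\le C\big(1+\inf_{B_1}g_r\big)\le C'(1+T_f(r)).
\end{equation}

By a \emph{weight} we mean a function $G\ge0$ of class $C^1$, with compact support, such that
$$\Delta G=2\pi(\mu-\nu),$$
where $\mu$ is a probability measure with bounded density. We write $T(G,S)$, $T_f(G)$, $N_f(G,D)$, $\K_p(G)$ for the quantities obtained by putting $G$ in place of $g_r$. A weight lies in $W^{2,p}$ for every finite $p$, so it can be approximated in these norms by test functions. Hence
\begin{equation}\label{jensen}
T(G,dd^cu)=\frac12\Big(\int u\,d\mu-\int u\,d\nu\Big)
\end{equation}
for every admissible $u$. Below, the constants $C$ and $O(1)$ never depend on $r$ or on $G$, unless we say otherwise.

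For a meromorphic section $s$ of a vector bundle, the order of $\dv s$ along a prime divisor is the smallest order of a component of $s$.

\begin{lemma}\label{bochner}
Let $L$ be a Hermitian line bundle on $M$, and let $s\not\equiv0$ be a meromorphic section of $\Lambda^p\Omega_M\otimes L$. For every weight $G$,
$$\int\log|s|\,d\mu\ge T(G,[\dv s])-T(G,c_1(L))-\K_p(G)-O(1).$$
For a section of $\Omega_M^{\otimes w}\otimes L$, the same holds with $w\K_1(G)$ in place of $\K_p(G)$.
\end{lemma}

\begin{proof}
Divide $s$ by a local equation of its divisor, to get a holomorphic section $s_0$. Then $\log|s_0|^2$ is quasi-plurisubharmonic. Away from the zeros of $s_0$, the form $dd^c\log|s_0|^2$ is bounded below by minus the curvature of the bundle in the direction of $s_0$. On a K\"ahler manifold, the trace of the curvature of $\Omega_M$ is minus the Ricci tensor. Hence, as measures,
$$\frac1{4\pi}\Delta\log|s|^2\,dV\ge\big([\dv s]-c_1(L)\big)\wedge\frac{\alpha^{m-1}}{(m-1)!}-\frac{\kappa}{2\pi}\,dV,$$
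with $\kappa=\kappa_p$ in the first case and $\kappa=w\kappa_1$ in the second. Now apply (\ref{jensen}).
\end{proof}

\noindent{\bf B. The entropy of a weight}. The following lemma is the only place where the gauge is used.

\begin{lemma}\label{entropy}
Let $G\le g_r$ be a weight whose measure $\mu=P\,dV$ is carried by $B_r$. Then
$$\int\log\frac1P\,d\mu\le C\big(v(r)+\K_m(r)\big).$$
\end{lemma}

\begin{proof}
For any function $Q$ which is positive almost everywhere, the concavity of the logarithm gives
\begin{equation}\label{gibbs}
\int\log\frac QP\,d\mu\le\log\int_{B_r}Q\,dV.
\end{equation}
For a gauge of type (a), take $Q=1$.

For a gauge of type (b), let $L$ be the line bundle with curvature $\Theta$. We claim that, for some integer $b$, the bundle $K_M\otimes L^b$ has a holomorphic section $s\not\equiv0$ with $\int_M|s|^2dV<\infty$. This is the usual application of the $L^2$ estimate for $(m,1)$-forms with values in a semi-positive line bundle on a complete K\"ahler manifold \cite[Th\'eor\`eme 4.1]{Dem}.

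Indeed, take coordinates $z$ centred at a point $x_0$ where $\Theta>0$. Let $\zeta$ be a cut-off function equal to $1$ near $x_0$, supported where $\Theta>0$ and $|z|<1$. Put $\psi_\delta=m\zeta\log(|z|^2+\delta)$. For $b$ large, $b\Theta+dd^c\psi_\delta\ge\Theta$ for all $0<\delta<1$. Let $s_0$ be a smooth section of $K_M\otimes L^b$, supported in the support of $\zeta$, which is holomorphic and non-zero near $x_0$. The $L^2$ estimate gives solutions of $\bar\partial u_\delta=\bar\partial s_0$ with $\int|u_\delta|^2e^{-\psi_\delta}dV$ bounded independently of $\delta$. A weak limit $u$ is square-integrable on $M$ and holomorphic near $x_0$, and $|u|^2|z|^{-2m}$ is integrable near $x_0$. So $u(x_0)=0$, and $s=s_0-u$ proves the claim.

Take $Q=|s|^2$ in (\ref{gibbs}). The right side is bounded, and Lemma \ref{bochner} gives
$$-\int\log Q\,d\mu\le2b\,T(r,\Theta)+2\K_m(r)+O(1).\qedhere$$
\end{proof}

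\noindent{\bf C. A weight between two Green functions}. Fix $r\ge2$, $0<\epsilon\le r/8$ and $\Lambda\ge1$. Put $\phi=r-\rho$ and $A=\{0<\phi<\epsilon\}$, and define
$$\lambda=\frac{\Lambda\epsilon}{\phi^3}\ \text{ on }A,\qquad\lambda=0\ \text{ elsewhere}.$$
By completeness, $B_r$ is relatively compact. The only regularity of $\rho$ that we use is $|\nabla\rho|\le1$.

\begin{lemma}\label{weight}
There is a weight $G$, positive on $B_r$, such that
$$g_{r-\epsilon}\le G\le g_r\qquad\text{and}\qquad\mu=\frac1{2\pi}\lambda G\,dV.$$
The number $J=\int\log(\epsilon/\phi)\,d\mu$ is finite and non-negative, and
\begin{equation}\label{depth}
\Lambda J^2\le\int\log\frac{t}{G}\,d\mu,\qquad\text{where }t=\sup g_r .
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants may depend on $r,\epsilon,\Lambda$. Let $\mathcal H$ be the Hilbert space of all $u\in H^1_0(B_r)$ with $\int\lambda u^2dV<\infty$. There is a unique $G\in\mathcal H$ such that
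\begin{equation}\label{weak}
\int(\nabla G\cdot\nabla u+\lambda Gu)\,dV=2\pi\int u\,d\nu\qquad\text{for all }u\in\mathcal H .
\end{equation}
Testing successively with $G^-$, $(G-g_r)^+$ and $(g_{r-\epsilon}-G)^+$ gives $g_{r-\epsilon}\le G\le g_r$. For the last test, note that $\lambda=0$ on $B_{r-\epsilon}$. Since $\lambda$ is locally bounded in $B_r$, the function $G$ is $C^1$ and positive there.

We show that $G$ decays rapidly at the boundary. Let $\beta\ge1$ and $\delta>0$. Put $\eta=\zeta\,(\phi+\delta)^{-\beta}$, where $\zeta$ is a Lipschitz cut-off equal to $0$ for $\phi\ge\epsilon$ and to $1$ for $\phi\le\epsilon/2$. Testing (\ref{weak}) with $\eta^2G$ gives
$$\int\big(|\nabla(\eta G)|^2+\lambda\eta^2G^2\big)\,dV=\int|\nabla\eta|^2G^2\,dV.$$
Where $\phi<\epsilon/(2\beta^2)$ we have $|\nabla\eta|^2\le\beta^2\eta^2/\phi^2\le\lambda\eta^2/2$. So $\int\lambda\eta^2G^2dV$ is bounded independently of $\delta$. Thus $G\phi^{-\beta}\in L^2(A)$ for every $\beta$.

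The function $G$ is subharmonic in $A$. Apply the mean value inequality, and then the interior gradient estimate, on balls of radius comparable to $\phi$. This gives
$$G+|\nabla G|=O(\phi^\beta)\qquad\text{for every }\beta.$$
Consequently the extension of $G$ by zero is $C^1$, the function $\lambda G$ is bounded, and $J$ is finite. Cutting off test functions near $\phi=0$ shows that $\Delta G=\lambda G-2\pi\nu$ on all of $M$. Integrating this equation, we see that $\mu$ has mass one. So $G$ is a weight. For every locally Lipschitz function $u$ on $M$ we have
\begin{equation}\label{parts}
-\int\nabla G\cdot\nabla u\,dV=2\pi\Big(\int u\,d\mu-\int u\,d\nu\Big).
\end{equation}

We use (\ref{parts}) twice. First take $u=\log\frac{t+\delta}{G+\delta}$, which satisfies $0\le u\le\log(t/G)$. Letting $\delta\to0$ gives
$$\int_{B_r}\frac{|\nabla G|^2}G\,dV\le2\pi\int\log\frac tG\,d\mu .$$
Next take $u=\log^+(\epsilon/\max\{\phi,\delta\})$, which vanishes on the support of $\nu$. Letting $\delta\to0$ gives
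$$2\pi J\le\int_A\frac{|\nabla G|}\phi\,dV\le\Big(\int_A\frac{|\nabla G|^2}G\,dV\Big)^{1/2}\Big(\int_A\frac G{\phi^2}\,dV\Big)^{1/2}.$$
Since $\lambda\ge\Lambda/\phi^2$ on $A$, the last integral is at most $2\pi/\Lambda$. The two estimates together give (\ref{depth}).
\end{proof}

\noindent{\bf D. The main estimate}. As in \cite{RS}, the parameters are now chosen according to the growth of the functions under study.

\begin{theorem}[Calculus Lemma]\label{calculus}
Let $\tau:[1,\infty)\to[2,\infty)$ be non-decreasing, and assume that
$$v(r)+\K_m(r)+\sup g_r=O(\tau(r)).$$
Then there is a set $E$ with $\int_Edr/r<\infty$ such that, for each $r\ge2$ outside $E$, some weight $G$ has the following two properties.

(i) $g_{r'}\le G\le g_r$ for some $r'\in[1,r)$ with $\tau(r)-\tau(r')\le1$.

(ii) For every measurable function $\Gamma\ge0$,
$$\int\log\Gamma\,d\mu\le\log\int G\,\Gamma\,dV-2\log r+5\log\tau(r)+O(1),$$
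where $O(1)$ depends neither on $r$ nor on $\Gamma$.
\end{theorem}

\begin{proof}
Let $E$ be the set of all $r\ge2$ such that $\tau(r)-\tau(re^{-1/\tau(r)^2})>1$. For an integer $j\ge2$ put $r_j=\inf\{r:\tau(r)\ge j\}$. Suppose that $r\in E$ and $j\le\tau(r)<j+1$. Then $\tau(re^{-1/\tau(r)^2})<j$, so $r_j\le r\le r_je^{1/j^2}$. Hence $\int_Edr/r\le\sum j^{-2}<\infty$.

Fix $r\ge2$ outside $E$, and write $\tau=\tau(r)$. Apply Lemma \ref{weight} with
$$\epsilon=\frac r{2\tau^2},\qquad\Lambda=\tau .$$
Since $r'=r-\epsilon\ge re^{-1/\tau^2}$, property (i) holds. By the definition of $\lambda$,
\begin{equation}\label{loglambda}
\int\log\lambda\,d\mu=\log\frac\Lambda{\epsilon^2}+3J=5\log\tau-2\log r+\log4+3J .
\end{equation}
The density of $\mu$ is $P=\lambda G/2\pi$. So (\ref{depth}), Lemma \ref{entropy} and (\ref{loglambda}) give
$$\tau J^2\le\log t+\int\log\frac1P\,d\mu+\int\log\lambda\,d\mu\le C\tau+3J .$$
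Therefore $J=O(1)$. Finally, by the concavity of the logarithm,
$$\int\log\Gamma\,d\mu\le\log\int\frac\Gamma\lambda\,d\mu+\int\log\lambda\,d\mu\le\log\int G\,\Gamma\,dV+\int\log\lambda\,d\mu .$$
Together with (\ref{loglambda}), this proves (ii).
\end{proof}

\section{Holomorphic mappings into projective manifolds}

\noindent{\bf A. The Logarithmic Derivative Lemma}. Let $F$ be a meromorphic map from $M$ to a projective space, with local reduced representations ${\bf F}$. Put $F^*\omega=dd^c\log\|{\bf F}\|^2$ and $T_F(r)=T(r,F^*\omega)$. Let $l$ be a linear form of norm one with $l({\bf F})\not\equiv0$. By (\ref{jensen}),
\begin{equation}\label{prox}
0\le\int\log\frac{\|{\bf F}\|}{|l({\bf F})|}\,d\mu=T_F(G)-T(G,[\dv l({\bf F})])+O(1).
\end{equation}

The proof of the next theorem uses Ahlfors' device of a small exponent \cite{Ahl}.

\begin{theorem}[Logarithmic Derivative Lemma]\label{ldl}
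Let $\tau$, $r$, $G$ be as in Theorem \ref{calculus}. Let $\Psi$ be a finite family of meromorphic functions on $M$. Assume that each of them is a quotient $l_1({\bf F})/l_0({\bf F})$ of two linear forms not vanishing identically, for some meromorphic map $F$ with $T_F=O(\tau)$. Then
$$\int\log\sum_{\psi\in\Psi}\Big|\frac{d\psi}\psi\Big|^2d\mu\le-2\log r+7\log\tau(r)+O(1).$$
\end{theorem}

\begin{proof}
We may assume that the linear forms have norm one. Put $\beta=1/\tau(r)$. For $\psi=l_1({\bf F})/l_0({\bf F})$ in $\Psi$, set
$$u=\log\frac{|l_0({\bf F})|^{2\beta}+|l_1({\bf F})|^{2\beta}}{\|{\bf F}\|^{2\beta}},\qquad
\Gamma_\psi=\frac{|\psi|^{2\beta}}{(1+|\psi|^{2\beta})^2}\Big|\frac{d\psi}\psi\Big|^2 .$$
The current $dd^cu+\beta F^*\omega$ is positive. Away from the zeros of $l_0({\bf F})l_1({\bf F})$, its trace is a fixed positive multiple of $\beta^2\Gamma_\psi$. Moreover $u\le\log2$, and $\int u\,d\nu$ is bounded below independently of $\beta$. So (\ref{jensen}) gives
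$$\beta^2\int G\,\Gamma_\psi\,dV\le C(\beta T_F(r)+1)=O(1).$$
By (\ref{prox}), we also have $\beta\int\big|\log|\psi|\big|\,d\mu=O(1)$. Since $(1+x)^2/x\le4\max\{x,1/x\}$ for $x>0$,
$$\log\sum_\psi\Big|\frac{d\psi}\psi\Big|^2\le\log\sum_\psi\Gamma_\psi+2\beta\sum_\psi\big|\log|\psi|\big|+\log4 .$$
Integrate against $\mu$, and apply Theorem \ref{calculus} with $\Gamma=\sum\Gamma_\psi$. As $\int G\,\Gamma\,dV=O(\tau(r)^2)$, the result follows.
\end{proof}

\noindent{\bf B. The proofs of Theorems \ref{main} and \ref{gauss}}.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\tau=2+T_f+\K_n+v$. By (\ref{harnack}), Theorem \ref{calculus} applies. Let $r\notin E$, and let $G$ be the corresponding weight.

The pull-back of logarithmic $n$-forms defines a meromorphic section $s\not\equiv0$ of
$$\Lambda^n\Omega_M\otimes f^*(K_X+D)^{-1}.$$
The pull-back of a logarithmic form has at most simple poles, so $\dv s\ge-(f^*D)_{\rm red}$. Lemma \ref{bochner} gives
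\begin{equation}\label{lower}
T_{f,K_X+D}(G)\le N_f^{(1)}(r,D)+\K_n(r)+\int\log|s|\,d\mu+O(1).
\end{equation}

Near any point of $X$ there are rational functions $z_1,\dots,z_n$ forming local coordinates centred at that point, with $D=\{z_1\cdots z_j=0\}$ for some $j\ge0$. The logarithmic differentials of $z_1,\dots,z_j,1+z_{j+1},\dots,1+z_n$ form a local basis of $\Omega_X(\log D)$. By compactness, finitely many such systems suffice. Let $\Psi$ consist of the compositions of these rational functions with $f$. Then
$$|s|\le C\Big(\sum_{\psi\in\Psi}|d\psi/\psi|^2\Big)^{n/2}.$$
All these rational functions are quotients of sections of one very ample line bundle, and $f(M)$ is Zariski dense in $X$. So Theorem \ref{ldl} applies, and
$$\int\log|s|\,d\mu\le-n\log r+O(\log\tau(r)).$$

Finally, $0\le g_r-G\le g_r-g_{r'}$. Hence
$$|T_{f,K_X+D}(r)-T_{f,K_X+D}(G)|\le C\big(T_f(r)-T_f(r')\big)\le C .$$
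Inserting the last two estimates in (\ref{lower}) proves the inequality. If $n=m$, take $v=1+T_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Let $K$ be the Gauss curvature. Then $K\le0$ and $f^*\omega=-\frac1{4\pi}K\,dV$, so $\K_1=2T_f$. The inequality is Theorem \ref{main} for $X=\PP^1(\C)$ and $D=a_1+\dots+a_q$. The case $q=0$ shows that $T_f(r)\to\infty$. Dividing by $T_f(r)$, we get
$$\sum_j\delta_f^{(1)}(a_j)\le4-\limsup_{r\to\infty,\ r\notin E}\frac{\log r}{T_f(r)}.$$
For large $r$, the interval $[r/2,r]$ is not contained in $E$. Since $T_f$ is non-decreasing, the restriction $r\notin E$ does not change the upper limit.
\end{proof}

\section{Holomorphic mappings into $\PP^n(\C)$}

Let $f$ be as in Theorem \ref{cartan}. We regard it as a linearly non-degenerate map to $\PP^k(\C)$. Put $L=f^*\mathcal O(1)$, with the Fubini--Study metric. Let $V$ be the space of linear forms on $\C^{k+1}$, viewed as a subspace of $H^0(M,L)$. In general $M$ has no holomorphic vector fields, so we first construct the Wronskian intrinsically.

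\medskip
\noindent{\bf A. The osculating flag}. For $x\in M$, let $V_j(x)\subset V$ consist of the sections vanishing to order at least $j$ at $x$. Outside a proper analytic subset $Z$, these spaces form holomorphic subbundles
$$V=V_0\supset V_1\supset\dots\supset V_p\supset V_{p+1}=0,\qquad V_p\neq0,$$
of the trivial bundle. Let $d_j$ be the rank of $V_j/V_{j+1}$; thus $d_0=1$. For $1\le j\le p$, the bundle $V_j$ is the kernel of a holomorphic jet map. So it defines a meromorphic map $F_j$ from $M$ to a Grassmannian, which we embed by Pl\"ucker coordinates. We have $\det(V/V_j)=F_j^*\mathcal O(1)$.

The tensor of derivatives of order $j$ gives an injection
$$\iota_j:V_j/V_{j+1}\to\Omega_M^{\otimes j}\otimes L .$$
Let $l_0,\dots,l_k$ be a basis of $V$, and let $x\mapsto\sum c_b(x)l_b$ be a local section of $V_j$. In local coordinates and a local frame of $L$, this means that $\sum c_b\,\partial^\gamma l_b=0$ for $|\gamma|<j$. Differentiating, we obtain
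$$\sum_b(\partial_ic_b)\,\partial^\gamma l_b=-\sum_bc_b\,\partial_i\partial^\gamma l_b\qquad(|\gamma|<j).$$
Hence the second fundamental form of $V_j$ induces a map
$$\theta_j:V_j/V_{j+1}\to(V_{j-1}/V_j)\otimes\Omega_M,$$
and
\begin{equation}\label{iota}
\iota_j=-(\iota_{j-1}\otimes{\rm id})\circ\theta_j .
\end{equation}
In particular $\theta_j$ is injective, so $d_j\ge1$ for all $j\le p$. It follows that
$$p\le k\qquad\text{and}\qquad k\le w:=\sum_jjd_j\le\frac{k(k+1)}2 .$$

For $1\le j\le p+1$, put $n_j=\sum_{i<j}d_i$ and $w_j=\sum_{i<j}id_i$, and define
$$W_j=\bigotimes_{i<j}\Lambda^{d_i}\iota_i:\ \det(V/V_j)\to\Omega_M^{\otimes w_j}\otimes L^{n_j}.$$
Wherever all the $F_i$ are holomorphic, the $V_i$ extend as subbundles. By continuity, the elements of the extended $V_i(x)$ still vanish to order at least $i$ at $x$. So $W_j$ is holomorphic outside a set of codimension two.

Fix a generator of $\det V$. Then $W=W_{p+1}$ extends to a holomorphic section of $\Omega_M^{\otimes w}\otimes L^{k+1}$, and $W\not\equiv0$. Up to constant factors, its local components are determinants
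\begin{equation}\label{wronskian}
\det(\partial^{\gamma_a}l_b)_{0\le a,b\le k},\qquad|\gamma_a|\le p,
\end{equation}
in which exactly $d_i$ of the multi-indices have length $i$. To see this, compute at a point of $M\setminus Z$ in a basis adapted to the flag; the matrix is then block triangular.

A Hermitian inner product $h$ on $V$ induces metrics on the bundles $V_j/V_{j+1}$ and on the Grassmannians. Put $e_h=\sum_{j=1}^p|dF_j|_h^2$. The differential of $F_j$ is the second fundamental form of $V_j$. So (\ref{iota}) gives, at each point of $M\setminus Z$,
\begin{equation}\label{pointwise}
|W_j|_h\le C\,|\iota_0|_h^{n_j}\,e_h^{w_j/2},
\end{equation}
where $C$ depends only on $k$ and $m$. The metrics on $\Omega_M$ and $L$ are kept fixed here. We omit the index $h$ for the standard inner product, for which $|\iota_0|=1$.

\medskip
\noindent{\bf B. The growth of the flag}. We apply Theorem \ref{calculus} with
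$$\tau=2+T_f+\K_1+v+\sum_{j=1}^pT_{F_j}.$$
In the rest of the proof, $r\notin E$ and $G$ is the corresponding weight.

\begin{lemma}\label{flag}
We have $\tau(r)=O\big(T_f(r)+\K_1(r)+v(r)\big)$ for $r\notin E$.
\end{lemma}

\begin{proof}
Let $1\le j\le p$. Locally $|W_j|=|\widetilde W_j|\,\|{\bf F}_j\|$, where $\widetilde W_j$ is a section of $\Omega_M^{\otimes w_j}\otimes L^{n_j}$. It is holomorphic, by Hartogs' theorem. The argument of Lemma \ref{bochner} therefore gives
$$T_{F_j}(G)\le n_jT_f(r)+w_j\K_1(r)+\int\log|W_j|\,d\mu+O(1).$$
We have $\int G\,e\,dV=O(\tau(r))$. By (\ref{pointwise}) and Theorem \ref{calculus}(ii), the last integral is at most $C\log\tau(r)$. By Theorem \ref{calculus}(i), $T_{F_j}(r)\le T_{F_j}(G)+1$. Summing over $j$, we find
$$\tau(r)\le C\big(T_f(r)+\K_1(r)+v(r)+\log\tau(r)\big),$$
and the lemma follows.
\end{proof}

\noindent{\bf C. A general inequality}. Let $l_1,\dots,l_q$ be elements of $V$ of norm one which span $V$. Write $|l_j|(x)\le1$ for the norm of the section $l_j$ at $x$, and put $\lambda_j=\log(1/|l_j|)\ge0$.

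\begin{theorem}\label{general}
With the above notation,
\begin{align*}
\int\max_B\sum_{j\in B}\lambda_j\,d\mu+T(G,[\dv W])\ \le\ &(k+1)T_f(G)+w\big(\K_1(r)-\log r\big)\\
&+O(\log\tau(r)),
\end{align*}
where $B$ runs over the subsets of $\{1,\dots,q\}$ for which $(l_j)_{j\in B}$ is a basis of $V$.
\end{theorem}

\begin{proof}
Fix $B$. Consider the Pl\"ucker coordinates $P_I$ of $F_1,\dots,F_p$ with respect to the basis $(l_j)_{j\in B}$. Let $\Psi_B$ be the family of all quotients $P_I/P_{I'}$ of two coordinates of the same $F_i$, neither of which vanishes identically.

Let $x\notin Z$ be a point where none of these coordinates, and none of the $l_j$, vanishes. Let $h$ be the inner product on $V$ for which the vectors $l_j/|l_j|(x)$, $j\in B$, are orthonormal. Then $|\iota_0|_h=\sqrt{k+1}$ at $x$, and the $h$-norm of $\bigwedge_{j\in B}l_j$ is $\prod_{j\in B}|l_j|(x)$.

The inner product $h$ is diagonal in our basis. So there are constants $c_I>0$ such that, up to a fixed normalizing factor,
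$$|dF_i|_h^2=\frac{\sum_{I<I'}c_Ic_{I'}\,|P_I\,dP_{I'}-P_{I'}\,dP_I|^2}{\big(\sum_Ic_I|P_I|^2\big)^2}\le\max_{\psi\in\Psi_B}\Big|\frac{d\psi}\psi\Big|^2 .$$
The right side does not involve $h$. Put $\Psi=\bigcup_B\Psi_B$. Then (\ref{pointwise}), with $j=p+1$, gives almost everywhere
$$\log|W|+\max_B\sum_{j\in B}\lambda_j\le\frac w2\log\sum_{\psi\in\Psi}\Big|\frac{d\psi}\psi\Big|^2+O(1).$$

Integrate against $\mu$. By Theorem \ref{ldl}, the right side contributes at most $-w\log r+O(\log\tau(r))$. By Lemma \ref{bochner},
$$\int\log|W|\,d\mu\ge T(G,[\dv W])-(k+1)T_f(G)-w\K_1(r)-O(1).$$
This proves the theorem.
\end{proof}

\noindent{\bf D. The proofs of Theorem \ref{cartan} and its corollaries}. Let $l_j$ be the restriction to $\C^{k+1}$ of an equation of $H_j$, normalized to have norm one. We use Nochka's weights in the following form (see \cite{Noc}, \cite[Theorem A3.4.3]{Ru}, and \cite[Section 4.E]{RS} for the last inequality).

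\begin{lemma}[Nochka]\label{nochka}
Assume that $q>2n-k+1$. There are numbers $\omega_1,\dots,\omega_q>0$ and $\vartheta$ such that
$$\vartheta\omega_j\le1,\qquad1\le\vartheta\le\frac{2n-k+1}{k+1},\qquad\vartheta\Big(\sum_j\omega_j-k-1\Big)=q-2n+k-1,$$
and such that, everywhere on $M$,
$$\sum_j\omega_j\lambda_j\le\max_B\sum_{j\in B}\lambda_j+O(1).$$
If $k=n$, one can take $\vartheta=\omega_1=\dots=\omega_q=1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cartan}]
By Lemma \ref{fmt}, the inequality for a family of hyperplanes implies the inequality for any subfamily. So we may assume that $q>2n-k+1$. Put $m_j=\int\lambda_j\,d\mu$. By (\ref{prox}),
$$m_j=T_f(G)-N_f(G,H_j)+O(1)\le T_f(G)+O(1).$$
Write $m_j=(1-\vartheta\omega_j)m_j+\vartheta\omega_jm_j$. Lemma \ref{nochka} and Theorem \ref{general} give
\begin{align*}
\sum_jm_j+\vartheta\,T(G,[\dv W])\ \le\ &(2n-k+1)T_f(G)+\vartheta w\big(\K_1(r)-\log r\big)\\
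&+O(\log\tau(r)).
\end{align*}
We have $k\le\vartheta w\le k(2n-k+1)/2$. Also $|T_f(r)-T_f(G)|\le1$ and $N_f(G,H_j)\le N_f(r,H_j)$. Dropping the term containing $W$ and using Lemma \ref{flag}, we obtain the stated inequality.

Now suppose that $k=n$, so that $\vartheta=1$. Let $Y$ be a prime divisor of $M$. The forms $l_j$ which vanish along $Y$ are linearly independent, by general position. Complete them to a basis of $V$, and use (\ref{wronskian}) with $p\le n$. This gives
$$\operatorname{ord}_YW\ge\sum_j(\operatorname{ord}_Yl_j-n)^+ .$$
Hence
$$\sum_jN_f(G,H_j)-T(G,[\dv W])\le\sum_jN_f^{(n)}(r,H_j),$$
which proves the truncated form. If $f$ has rank $m$ at some point, take $v=1+T_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{defect}]
The largest eigenvalue of the semi-positive form $f^*\omega$ is at most its trace. So the curvature assumption gives $\K_1\le cT_f+O(1)$, and the remainder in Theorem \ref{cartan} is $o(T_f(r)+\log r)$. The case $q=0$ shows that $\log r=O(T_f(r))$ outside $E$. Hence $T_f(r)\to\infty$, and the remainder is $o(T_f(r))$ outside $E$. Divide the inequality by $T_f(r)$, and let $r\to\infty$ outside $E$.
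\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss2}]
In both cases $c_1(K_M)=f^*\omega$, so we can take $c=1$. In case (a), $f$ has rank $m=1$, and $1+T_f$ is a gauge. In case (b), take $\Theta=dd^c\log(1+|z|^2)$, where $z$ is the immersion into $\C^N$. Since $|z|\le|z(o)|+r$ on $B_r$, Lemma \ref{fmt} gives $v(r)=O(\log r)$.

Corollary \ref{defect} now bounds the sum of the defects by $(2n-k+1)(k+2)/2$. The two integer factors have sum $2n+3$, so their product is at most $(n+1)(n+2)$.
\end{proof}

\end{document}
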